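\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Exceptional points of growing degree on the modular curves $X_0(p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
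Box determined the quadratic points not coming from $X_0(N)^+$ on several modular curves $X_0(N)$ of positive Mordell--Weil rank. Parent bounded the height of such points on $X_0(p)$ by $O(p^5\log p)$, assuming a conjecture of Brumer. In this paper we treat all degrees $d\le p^{1/2-\eps}$, unconditionally. For large primes $p$, a non-CM point of degree $d$ on $X_0(p)$ either is Galois conjugate to its Atkin--Lehner image or has $j$-height at most $d\,p^{1+\eps}$. It follows that a non-CM elliptic curve over a field of odd degree $d$ has at most three prime isogeny degrees larger than $c(\eps)d^{2+\eps}$.

The main tool is an effective inequality of Vojta type on $X_0(p)\times X_0(p)$, valid for points of equal height. We apply it to the pairs of conjugates of one point.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime. Mazur \cite{mazur78} determined the rational points on $X_0(p)$, and Merel \cite{merel} proved that $X_1(p)$ has no non-cuspidal point of degree $d$ once $p$ is large in terms of $d$. Points of degree $d>1$ on $X_0(p)$ are harder to control, because they need not reduce to a cusp at any prime. Momose \cite{momose} and Larson and Vaintrob \cite{lv} studied them over a fixed number field. Banwait and Derickx \cite{bd} obtained bounds depending only on $d$ for several classes of isogeny characters.

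For $d=2$ and small levels there are complete lists, due to Bruin and Najman \cite{bn}, Ozman and Siksek \cite{os}, Box \cite{box} and others. Box treated curves with infinite Mordell--Weil group. In most of his cases the rank is carried by the quotient $X_0(N)^+$, and symmetric Chabauty relative to this quotient finds the points that do not come from it. Extending his terminology, we call a non-cuspidal point $P\in X_0(p)(\Qbar)$ \emph{exceptional} if $w_p(P)$ is not a Galois conjugate of $P$. Every non-CM point of odd degree is exceptional.

The gonality of $X_0(p)$ grows linearly with $p$. By Frey's consequence \cite{frey} of Faltings' theorem, there are therefore only finitely many points of degree less than a small multiple of $p$. That argument gives no bound for their height. Parent \cite{parent} proposed to obtain one from the winding quotient of $J_0(p)$. Assuming Brumer's conjecture on the dimension of this quotient, he proved that exceptional quadratic points have $j$-height $O(p^5\log p)$.

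There have been two very recent developments. Turcas \cite{turcas} deduced from the Bombieri--Lang conjecture that, for each fixed $d$, the curve $X_0(p)$ has no non-cuspidal non-CM point of degree $d$ when $p$ is large. A proof of that conjecture is claimed in \cite{openai}. Moreover, Alp\"oge has announced an explicit form of this statement for $p>Cd^4$; see \cite[\S1.4]{turcas}. We use none of these results. They do not apply when $d$ is larger than a constant multiple of $p^{1/4}$.

In this paper we carry out Parent's programme, with no hypothesis, for all degrees up to almost the square root of the level. We write $h(P)$ for the absolute logarithmic Weil height of $j(P)$.

\begin{theorem}[Main theorem]\label{main}
For every $\eps>0$ there is an effectively computable $p_0(\eps)$ with the following property. Let $p\ge p_0(\eps)$ be prime, and let $P\in X_0(p)(\Qbar)$ be an exceptional non-CM point of degree $d\le p^{1/2-\eps}$. Then
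\[
h(P)\le d\,p^{1+\eps}.
\]
\end{theorem}

In particular all these points can be computed. The table compares the theorem with the results above, for exceptional non-CM points and large $p$.

\begin{center}
\begin{tabular}{lll}
Source & Degrees & Conclusion\\ \hline
Faltings, Frey & $d\le cp$ & finitely many, no height bound\\
Parent (under Brumer's conjecture) & $d=2$ & $h\ll p^5\log p$\\
Turcas (under Bombieri--Lang) & $d$ fixed & none\\
Alp\"oge (announced) & $d\le cp^{1/4}$ & none\\
Theorem \ref{main} & $d\le p^{1/2-\eps}$ & $h\le dp^{1+\eps}$
\end{tabular}
\end{center}

As in the work of Bilu and Parent \cite{bp}, an upper bound for the height can be played against an isogeny estimate. This gives statements in which the height no longer appears.

\begin{theorem}\label{isog}
For every $\eps>0$ there is an effectively computable $c(\eps)$ with the following property. Let $E$ be a non-CM elliptic curve over a number field $K$ of degree $d$, and call a prime \emph{large} if it exceeds $c(\eps)d^{2+\eps}$.
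\begin{itemize}
\item[(i)] If $d$ is odd, then $E$ has a $K$-rational $p$-isogeny for at most three large primes $p$.
\item[(ii)] For any $d$, there are at most three large primes $p$ for which $E$ has a $K$-rational $p$-isogeny $E\to E'$ with $j(E')$ not Galois conjugate to $j(E)$.
\item[(iii)] For any $d$, the curve $E$ has no $K$-rational cyclic isogeny of degree $p^4$ with $p$ large.
\end{itemize}
\end{theorem}

The exponent $2$ is the one that CM curves attain. For $p\equiv3\pmod 4$, the curves with CM by $\Q(\sqrt{-p})$ give points on $X_0(p)$ of odd degree $O(p^{1/2}\log p)$. One expects that ``three'' can be replaced by ``no'' in Theorem \ref{isog}, and that the points in Theorem \ref{main} do not exist. We do not prove this, and we say nothing about points coming from $X_0(p)^+$; see Remark \ref{limits}.

The proof is a height comparison in the manner of Demjanenko and Manin \cite{manin}. Let $D$ be the sum of the conjugates of $P$. By the theorem of Kolyvagin and Logachev \cite{kl}, the class of $D$ is killed by the real Hecke operator with eigenvalues $L(f,1)$. We pair this relation with $D$ in the N\'eron--Tate pairing. The diagonal terms are large, and so there must be large negative terms between different conjugates. In Section \ref{method} we bound such terms. The geometric and Arakelov-theoretic input is supplied in Section \ref{input}, and the two theorems are deduced in Section \ref{results}.

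\section{An effective Vojta inequality}\label{method}

\subsection{Notation}
Throughout, $p$ is a sufficiently large prime. We write $X=X_0(p)$, $Y=Y_0(p)$, $J=J_0(p)$ and $w=w_p$, and $g\sim p/12$ is the genus. Implied constants are absolute and effective unless a dependence is indicated. A non-CM point is always understood to be non-cuspidal. Sums $\sum_v$ run over the places of a sufficiently large number field $K$, with weights $[K_v:\Q_v]/[K:\Q]$.

We identify a point $P$ with the class of $P-\infty$ in $J(\Qbar)\otimes\R$. Both cusps then become zero, by the Manin--Drinfeld theorem. We write $\langle\,,\rangle$ for the N\'eron--Tate pairing, normalised as in Section \ref{local}. It is positive definite and Galois invariant, and the Hecke operators and $w$ are self-adjoint.

For $n$ prime to $p$, let $C_n\subset X\times X$ be the irreducible correspondence given by cyclic $n$-isogenies, and put $C_n'=w\circ C_n$. Both have degree $\psi(n)=n\prod_{\ell\mid n}(1+1/\ell)$ over each factor, and $T_n=\sum_{k^2\mid n}C_{n/k^2}$. If $Q$ is non-CM, the divisors $C_nQ$ and $C_n'Q$, for all $n$, are reduced and pairwise disjoint. For non-CM points we put $\deg(P,Q)=n$ if $P\in C_nQ$, and $\deg(P,Q)=\infty$ if there is no such $n$. An isogeny of degree $n$ changes $h$ by $O(\log 2n)$; see \cite{pazuki}. Finally, $\Sigma$ is the numerical class of $\{\mathrm{pt}\}\times X+X\times\{\mathrm{pt}\}$.

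\subsection{Introduction}
Mumford's inequality \cite{mumford} bounds $\langle P,Q\rangle$ from above when $P\ne Q$. Vojta's inequality \cite{vojta} gives a bound on both sides, but it requires heights of very different sizes, in order to control the vanishing of an auxiliary section at $(P,Q)$. Conjugate points have equal height.

We therefore work with the whole lattice of auxiliary sections, in the spirit of Bost's slope method \cite{bost}. If a certain divisor is nef, these sections separate many jets at the given pairs of points. If the pairings are very negative, every short vector of the lattice has these jets equal to zero. Many successive minima are then large, which contradicts a bound for the covolume.

\subsection{Precise formulation}
We use two estimates, proved in Propositions \ref{mumford} and \ref{selfpair}. There is an absolute constant $c_0>0$ such that, for distinct $P,Q\in Y(\Qbar)$,
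\begin{equation}\label{in1}
\langle P,Q\rangle\le M(P,Q):=c_0\Big(\frac{h(P)+h(Q)}{p}+\log p\Big).
\end{equation}
Moreover
\begin{equation}\label{in2}
\langle P,P\rangle\ll h(P)+p\log p .
\end{equation}
For $P\neq Q$ put $\delta(P,Q)=M(P,Q)-\langle P,Q\rangle\ge0$. For non-CM points $P,Q$ and a set $\mathcal N$ of positive integers less than $p$, define
\[
I_{\mathcal N}(P,Q)=\sum_{n\in\mathcal N}\frac1n\sum_{Q'\in C_nQ,\ Q'\ne P}\delta(P,Q').
\]

Let $R\le p^{1/2}/8$ be a positive integer, and consider a $\Q$-divisor
\begin{equation}\label{Zdef}
Z=\sum_{n\le R}(z_nC_n+z_n'C_n'),\qquad 0\le z_n,z_n'\le 1/n .
\end{equation}
Put $\mathcal N=\{n\le R: z_n=1/n\}$. For non-CM points, let $z(P,Q)$ be the coefficient of the component of $Z$ through $(P,Q)$, or $0$ if there is none.

\begin{theorem}\label{vojtathm}
There is an absolute constant $c_1>0$ with the following property. Suppose that $\frac{p}{2R}\Sigma-Z$ is nef. Let $H\ge p\log p$, and let $D_1,D_2$ be sets of at most $p^{1/2}$ non-CM points, all of height at most $H$. Put
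\[
\gamma(P,Q)=\max\Big(0,\ \frac{I_{\mathcal N}(P,Q)}{c_1H}-\frac1R-z(P,Q)\Big).
\]
Then
\[
\sum_{(P,Q)\in D_1\times D_2}\min\big(1,\gamma(P,Q)\big)^2\ll\frac{R\,p\,(\log p)^3}{H}.
\]
\end{theorem}

\subsection{The auxiliary lattice}
Let $k$ be an even integer and put $m=Rk$. We take $k$ so divisible that $mZ$ is integral, and large in terms of all the other data. Let $V=H^0(X,\OO(k\,j^*\infty))$. Then $V\otimes V=H^0(X\times X,L)$ for a line bundle $L$ of class $k(p+1)\Sigma$.

Write $j_*\OO_X=\bigoplus_{i=0}^p\OO(-k_i)$. This gives functions $f_i\in\OO(Y)$, independent of $k$, such that the $j^af_i$ with $0\le a\le k-k_i$ form a basis $(\phi_\alpha)$ of $V$. After multiplying by integers, we may assume that $f_i$ is integral over $\Z[j]$, that $f_ij^{-k_i}$ is integral over $\Z[1/j]$, and that $f_i$ has an integral $q$-expansion at the cusp $0$. Let $\Lambda$ be the lattice with orthonormal basis $\phi_\alpha\otimes\phi_\beta$, and define
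\[
W=\{F\in\Lambda:\ F\text{ vanishes to order at least }m/n\text{ along }C_n\text{ for all }n\in\mathcal N\}.
\]

\begin{lemma}\label{minima}
The successive minima $\lambda_i\ge1$ of $W$ satisfy $\sum_i\log\lambda_i\ll m^3p(\log p)^3$.
\end{lemma}

\begin{proof}
Let $q$ be the parameter at the cusp $0$, so that $j=j(q^p)$. Write
\[
(q_1q_2)^{kp}F=\sum_{a,b\ge0}c(a,b)q_1^aq_2^b .
\]
Each $c(a,b)$ is an integral linear form on $\Lambda$. On the circle $|q|=e^{-2\pi/p}$ we have $j(q^p)=O(1)$. By Cauchy's inequality the form $c(a,b)$ has norm at most $\exp O(k+(a+b)/p)$.

Near the point $q_1=q_2=0$, the curve $C_n$ has an equation $\Phi=\prod(q_2-\zeta q_1^{a/d})$. There are $\psi(n)$ distinct factors, with $ad=n$ and $\zeta$ a root of unity, and one of them is $q_2-q_1^n$. Substitute $q_2=q_1^n(1+s)$. The coefficient of $q_1^Ns^i$ in $(q_1q_2)^{kp}F$ is
\[
l_{n,N,i}(F)=\sum_{a+nb=N}\binom bi c(a,b),
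\]
and the coefficient of $s$ in $\Phi$ has order at most $n\psi(n)$ in $q_1$.

Suppose that $F$ vanishes to order exactly $i<m/n$ along $C_n$. Then $F$ induces a non-zero section of $L(-iC_n)$ on the normalisation of $C_n$. By adjunction $-C_n^2\le4g\psi(n)$, so this line bundle has degree $O((k+i)p\psi(n))$. As $k\le m/n$, it follows that $l_{n,N,i}(F)\ne0$ for some $N\le N_0$, where $N_0\asymp mp\log p$.

Hence $W$ is the common kernel of the forms $l_{n,N,i}$ with $n\in\mathcal N$, $i<m/n$ and $N\le N_0$. There are $O(m^2p(\log p)^2)$ of them. Since $\binom bi\le(eN_0/m)^m$, each has norm at most $\exp O(m\log p)$. The covolume of the kernel is at most the product of the norms of the non-zero forms, so its logarithm is $O(m^3p(\log p)^3)$. The rank of $W$ is $O_p(k^2)$, and the lemma follows from Minkowski's second theorem.
\end{proof}

\subsection{Short vectors vanish}
Fix $(P,Q)\in D_1\times D_2$. As $Q$ is non-CM, $y=j-j(Q)$ is a local parameter at $Q$. Expanding in the second variable, we write $F=\sum_{s\ge0}G_sy^s$ with $G_s\in V\otimes\Qbar$.

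\begin{lemma}\label{liouville}
There is an absolute constant $c_1>0$ such that, for all non-zero $F\in W$ and all $s<k/2$,
\[
\ord_PG_s\ge\frac{m\,I_{\mathcal N}(P,Q)}{c_1H}-k-\frac{\log\|F\|}{H}.
\]
\end{lemma}

\begin{proof}
We may assume that $G_s\ne0$. Write $G_s=\sum_\alpha u_\alpha\phi_\alpha$. We first bound the height of the vector $(u_\alpha)$.

We use a theorem of Dwork and Robba \cite{dr}; see also \cite{bb}. Consider an algebraic function of degree at most $n$ with no pole or branch point in an open $v$-adic disc of radius $r$. The theorem says that its branches converge on the concentric disc of radius $r/c_v$. Here $c_v=n\ell^{1/(\ell-1)}$ if $v$ divides a prime $\ell\le n$, and $c_v=1$ otherwise. We take $n=p+1$, so that $\sum_v\log c_v\ll p$. The map $j$ is branched only over $0,1728,\infty$. Hence the expansions of the $\phi_\alpha$ at $Q$ converge for
\[
|y|_v<r_v:=\min(1,|j(Q)|_v,|j(Q)-1728|_v)/c_v ,
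\]
and $\sum_v\log(1/r_v)\ll H$. On this disc $|\phi_\alpha|_v\le\max(1,|j(Q)|_v)^k$, with an extra factor $O_p(2^k)$ if $v$ is infinite. Cauchy's inequality gives
\[
\sum_v\log\max_\alpha|u_\alpha|_v\le\log\|F\|+O(kH).
\]

For $Q'\in Y(\Qbar)$ put $\nu(Q')=\ord_{Q'}G_s\geq0$, so that $\sum\nu(Q')\le k(p+1)$. The norm of $G_s$ to $\Qbar[j]$ is a polynomial with roots $j(Q')$. The sum of the heights of its roots is the sum of its local logarithmic Mahler measures. Bounding these by the maximum on $|j|_v=1$, we get
\[
\sum_{Q'}\nu(Q')h(Q')\le(p+1)\big(\log\|F\|+O(kH)\big).
\]
Therefore $\sum\nu(Q')M(P,Q')\ll\log\|F\|+kH$.

The divisor of $G_s$ is principal, so $\sum\nu(Q')\langle P,Q'\rangle=0$. Together with \eqref{in2} this gives
\[
\sum_{Q'\ne P}\nu(Q')\delta(P,Q')=\nu(P)\langle P,P\rangle+\sum_{Q'\ne P}\nu(Q')M(P,Q')\ll\nu(P)H+\log\|F\|+kH .
\]
All terms on the left are non-negative. If $n\in\mathcal N$ and $Q'\in C_nQ$, then $\nu(Q')\ge m/n-s\ge m/(2n)$. So the left side is at least $\frac m2I_{\mathcal N}(P,Q)$.
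\end{proof}

\begin{proof}[Proof of Theorem \ref{vojtathm}]
Let $A_1=2m\,(D_1\times X)$ and $A_2=\frac k2(X\times D_2)$. Each is a sum of at most $kp/4$ fibres. The class of $L'=L(-mZ)$ is
\[
\Big(\frac{kp}2+k\Big)\Sigma+m\Big(\frac p{2R}\Sigma-Z\Big),
\]
and the canonical class is $(2g-2)\Sigma$. By Kodaira vanishing, the bundles $L'(-A_1)$, $L'(-A_2)$ and $L'(-A_1-A_2)$ have no higher cohomology. The Koszul complex shows that, over $\Qbar$,
\begin{equation}\label{surj}
H^0(X\times X,L')\longrightarrow H^0(A_1\cap A_2,L')\quad\text{is surjective.}
\end{equation}

Write $\gamma_1=\min(1,\gamma)$. For $\mu\geq0$, let $W_\mu\subset W\otimes\Qbar$ be the span of the $F\in W$ with $\log\|F\|\le\mu$. Consider a pair $(P,Q)$ with $m\gamma_1(P,Q)>\mu/H$, and put
\[
T=\lceil m\gamma_1(P,Q)+mz(P,Q)-\mu/H\rceil\le2m .
\]
Let $x$ be a local parameter at $P$. By Lemma \ref{liouville}, $W_\mu$ maps to zero in $\OO_{(P,Q)}/(x^T,y^{k/2})$.

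Let $\sigma$ be a local equation of $mZ$ at $(P,Q)$. Modulo $y$ it has order $mz(P,Q)$ in $x$. So the ideal it generates in $\OO_{(P,Q)}/(x^T,y^{k/2})$ has length at least $\frac k2(T-mz(P,Q))$. The space $W\otimes\Qbar$ contains $H^0(X\times X,L')$. By \eqref{surj}, the latter maps onto the direct sum of these ideals. Hence
\[
\operatorname{codim}W_\mu\ge\frac k2\sum_{(P,Q)}\max\big(0,\,m\gamma_1(P,Q)-\mu/H\big).
\]
The integral of the left side over $\mu\geq0$ is $\sum_i\log\lambda_i$. By Lemma \ref{minima},
\[
\tfrac14km^2H\sum_{(P,Q)}\gamma_1(P,Q)^2\ll m^3p(\log p)^3 .
\]
Since $m=Rk$, this is the theorem.
\end{proof}

\section{The input}\label{input}

To apply Theorem \ref{vojtathm} to the conjugates of a point we need four things:
\begin{itemize}
\item[(i)] the form \eqref{in1} of Mumford's inequality;
\item[(ii)] a comparison of $\langle P,P\rangle$ with $h(P)$;
\item[(iii)] divisors $Z$ that satisfy the nefness hypothesis;
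\item[(iv)] control over the conjugates of $P$ that are isogenous to $P$.
\end{itemize}
We take these in order.

\subsection{Local heights and Mumford's inequality}\label{local}
For degree zero divisors $A,B$ with disjoint supports we have $\langle A,B\rangle=-\sum_v[A,B]_v$. Here $[\,,]_v$ is N\'eron's symbol, normalised by $[\operatorname{div}f,B]_v=-\log|f(B)|_v$. If the supports share a point, the formula remains true with the symbols regularised by a local parameter at that point; see \cite{gross}. We now define functions $\iota_v(P,Q)$ that compute these symbols.

Let $v$ be finite. Let $\mathcal X$ be the minimal resolution of the Deligne--Rapoport model of $X$ over $\OO_K$; see the appendix to \cite{mazur77}. It is smooth away from $p$, and $j$ extends to a morphism $\mathcal X\to\PP^1$. For $v\mid p$, its reduction graph consists of two vertices, which carry the two cusps, joined by paths of length at most $3\log p$. Let $\iota_v(P,Q)\ge0$ be the intersection multiplicity on $\mathcal X$, multiplied by $-\log|\pi_v|_v$ for a uniformiser $\pi_v$. Then $[A,B]_v=\iota_v(A,B)$ for $v\nmid p$. For $v\mid p$ there is a vertical correction $-\frac12\sum A(x)B(x')r(x,x')$, where $r\le3\log p$ is the effective resistance on the graph.

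Let $v$ be infinite. Let $k_t$ be the heat kernel of the hyperbolic plane $\HH$, and let $K_t(z,z')=\sum k_t(z,\gamma z')>0$ be its sum over $\gamma\in\Gamma_0(p)/\pm1$. The area of $Y(\C)$ is $\mathcal V=\pi(p+1)/3$. We put
\[
\iota_v(z,z')=2\pi\int_0^\infty\big(K_t(z,z')-1/\mathcal V\big)\,dt .
\]
We need two elementary estimates. Let $z_0$ lie in the standard fundamental domain of $\mathrm{PSL}_2(\Z)$, and put $\phi(\varrho)=e^{-2\varrho}+\log^+(1/\varrho)$. Then, for $u\ge1$,
\begin{equation}\label{lattice}
\sum_{n\ne0}\phi\big(\dist(z_0,z_0+nu)\big)\ll\frac{\operatorname{Im}z_0}{u},\qquad\sum_{\gamma\in\mathrm{PSL}_2(\Z),\ \gamma\infty\ne\infty}e^{-2\dist(z_0,\gamma z_0)}\ll1 .
\end{equation}
The first follows by comparison with an integral. For the second, write $z_0=x_0+iy_0$ and let $a,b,c,d$ be the entries of $\gamma$. Then $e^{\dist(z_0,\gamma z_0)}\gg c^2y_0^2+(a-cx_0)^2+(d+cx_0)^2$, and we sum over $a,d$ and $c\neq0$.

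Put $y(z)=2+\log^+|j(z)|$. By \eqref{lattice} we have $K_1(z,z)\ll y(z)$. Selberg's bound $3/16$ for the spectral gap \cite{selberg} gives, for $t\ge1$,
\begin{equation}\label{gap}
|K_t(z,z')-1/\mathcal V|\le e^{-3(t-1)/16}\sqrt{K_1(z,z)K_1(z',z')}\ll e^{-3t/16}\sqrt{y(z)y(z')} .
\end{equation}
So the integral converges. Let $B$ be a degree zero divisor supported on $Y(\C)$. The function $\iota_v(\cdot,B)$ is harmonic away from $B$ and has the required logarithmic singularities. It is $O_B(\sqrt y)$ near the cusps, so it extends harmonically across them. Therefore $[A,B]_v=\iota_v(A,B)$. We use $K_t>0$ for $t\le1+3\log(y(z)y(z'))$, and \eqref{gap} for larger $t$, to obtain
\begin{equation}\label{greenlow}
\iota_v(z,z')\ge-O\Big(1+\frac{\log(y(z)y(z'))}p\Big).
\end{equation}

For every $v$, and a local parameter $x$ at $P$, put
\[
\iota_v(P,P)=\log\|dx\|_v:=\lim_{P'\to P}\big(\iota_v(P,P')+\log|x(P')|_v\big).
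\]
For finite $v$ this is the norm on the cotangent space given by $\mathcal X$. In all cases we write $\iota(P,Q)=\sum_v\iota_v(P,Q)$. By the product formula, $\iota(P,P)$ does not depend on $x$.

\begin{proposition}\label{mumford}
For all $P,Q\in Y(\Qbar)$, equal or not,
\begin{equation}\label{decomp}
\langle P,Q\rangle=-\iota(P,Q)+O\Big(\frac{h(P)+h(Q)}p+\log p\Big).
\end{equation}
If $P\ne Q$, then \eqref{in1} holds.
\end{proposition}

\begin{proof}
Choose $b\in\{1,3,5\}$ such that $b$ and $b'=b+1$ differ from $j(P)$ and $j(Q)$. Put $\xi_b=j^*(b)/(p+1)$. Its class is zero, so $\langle P,Q\rangle=-\sum_v[P-\xi_b,Q-\xi_{b'}]_v$. The vertical corrections contribute $O(\log p)$.

For finite $v$ we have $\iota_v(\xi_b,\xi_{b'})=0$ and $0\le(p+1)\iota_v(P,\xi_{b'})\le\log^+|j(P)-b'|_v^{-1}$. For infinite $v$, the sum of $K_t$ over a fibre of $j$ is the heat kernel of level one. So $\iota_v(\xi_b,\xi_{b'})=O(1)$ and
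\[
(p+1)|\iota_v(P,\xi_{b'})|\le\log^+|j(P)-b'|_v^{-1}+O(y(P)).
\]
The same holds for $Q$ and $\xi_b$. Summing over $v$ gives \eqref{decomp}. The inequality \eqref{in1} follows from it, by \eqref{greenlow} and the positivity of $\iota_v$ at finite places.
\end{proof}

\subsection{The N\'eron--Tate height of a point}

\begin{proposition}\label{selfpair}
The estimate \eqref{in2} holds for all $P\in Y(\Qbar)$. If $h=h(P)\ge p\log p$, then
\[
\langle P,P\rangle=\frac h6+O\Big(\frac hp+\sqrt{h\,p\log p}\Big).
\]
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the set of elliptic points of $X$; it has at most four elements. Suppose first that $P\notin\mathcal E$. Consider the section $\Theta=\Delta(z)\Delta(pz)(dq/q)^{12}$ of $\Omega_X^{\otimes12}$. It has order $p-11$ at both cusps, a pole of order $6$ or $8$ at each elliptic point, and no other zero or pole. We have $12\,\iota(P,P)=\sum_v\log\|\Theta(P)\|_v$. Put
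\[
s_v=\log^+|j(P)|_v+\log^+|j(wP)|_v,\qquad \kappa_v=\sum_{\rho\in\mathcal E}\max(0,\iota_v(P,\rho)).
\]

Let $v$ be finite. Then $(p+1)\iota_v(P,0+\infty)=s_v$. The $q$-expansion of $\Theta$ is primitive. So the divisor of $\Theta$ on $\mathcal X$ contains no fibre away from $p$, and for $v\mid p$ it does not contain the component through $\infty$. Its vertical multiplicities at $v\mid p$ define a function on the reduction graph whose Laplacian has total variation $O(p)$. This function is therefore $O(p\log p)$. Thus
\[
-\log\|\Theta(P)\|_v=\frac{p-11}{p+1}s_v-\theta_v+O(1_{v\mid p}\,p\log p),\qquad 0\le\theta_v\le8\kappa_v .
\]

Let $v$ be infinite, and let $z\in\HH$ represent $P$. Then $\log\|\Theta\|_v=\log\|\Theta\|_{\rm hyp}+12r(z)$, where
\[
r(z)=2\pi\sum_{\gamma\ne1}\int_0^1k_t(z,\gamma z)\,dt+2\pi\int_1^\infty\big(K_t(z,z)-1/\mathcal V\big)\,dt+O(1).
\]
The product formula for $\Delta$ gives $-\log\|\Theta\|_{\rm hyp}=s_v+O(\log(2+s_v)+\log p)$. The first two terms of $r(z)$ are non-negative. By \eqref{gap} and the standard bounds for $k_t$, they are $O(1+\sum_{\gamma\ne1}\phi(\dist(z,\gamma z)))$.

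To bound this sum, move $z$ to a point $z_0$ of the standard fundamental domain. The translations in the corresponding conjugate of $\Gamma_0(p)$ are the multiples of some $u\in\{1,p\}$. If $u=1$, then $j(wP)=j(pz_0)$. So in both cases $\operatorname{Im}z_0/u\ll1+s_v/p$. Among the other elements $\gamma$, only $O(1)$ satisfy $\dist(z,\gamma z)<1$, and this distance is small only if $\gamma$ is elliptic with a fixed point near $z$. The logarithmic terms of these elements are therefore $O(1+\kappa_v)$. By \eqref{lattice},
\[
-\log\|\Theta(P)\|_v=s_v-\theta_v+O(s_v/p+\log p),\qquad0\le\theta_v\ll\kappa_v .
\]

We have $\sum_vs_v=2h+O(\log p)$. By \eqref{decomp},
\begin{equation}\label{selfeq}
\langle P,P\rangle=\frac h6-\theta+O\Big(\frac hp+p\log p\Big),\qquad0\le\theta\ll\sum_v\kappa_v .
\end{equation}
This proves \eqref{in2} for $P\notin\mathcal E$. For $\rho\in\mathcal E$ we have $12\rho=C_{11}(C_{11}\rho)-C_{121}\rho$. As $11$ is inert in $\Q(i)$ and $\Q(\sqrt{-3})$, the points of $C_{11}\rho$ and $C_{121}\rho$ are not elliptic. They have bounded height, so $\langle\rho,\rho\rangle\ll p\log p$.

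Finally let $h\ge p\log p$. By \eqref{greenlow}, \eqref{decomp} and the Cauchy--Schwarz inequality,
\[
\sum_v\kappa_v\ll\sum_{\rho\in\mathcal E}|\langle P,\rho\rangle|+\frac hp+\log p\ll\sqrt{h\,p\log p}+\frac hp .
\]
Inserting this in \eqref{selfeq} completes the proof.
\end{proof}

\subsection{The nef divisors}
A divisor $\Gamma$ on $X\times X$ has degrees $e_1,e_2$ over the two factors and induces an endomorphism $[\Gamma]$ of $J$. By a theorem of Ribet \cite{ribet}, $\operatorname{End}(J_\C)\otimes\Q$ is the Hecke algebra. So these endomorphisms commute and are self-adjoint. With $\Tr$ the trace on $H^1(X(\C),\R)$, we have
\begin{equation}\label{inter}
\Gamma\cdot\Gamma'=e_1e_2'+e_2e_1'-\Tr([\Gamma][\Gamma']).
\end{equation}
If $\Gamma$ is an irreducible curve, adjunction gives $\Gamma^2\ge-2g(e_1+e_2)$.

The next lemma rests on the principle that a correspondence commuting with a Hecke correspondence is modular. This principle appears in the work of Edixhoven \cite{edixhoven} and of Clozel and Ullmo \cite{cu}.

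\begin{lemma}\label{rigid}
Let $\eta>0$ and let $p$ be large in terms of $\eta$. Let $\Gamma\subset(X\times X)_\C$ be an irreducible curve with $\Tr([\Gamma]^2)\ge p^{20\eta}(e_1+e_2)^2$. Then $\Gamma=C_m$ or $\Gamma=C_m'$ for some $m<p$.
\end{lemma}

\begin{proof}
The curve $\Gamma$ is not a fibre. By \eqref{inter} and adjunction, $\Tr([\Gamma]^2)\le2e_1e_2+2g(e_1+e_2)$, and so $e_1+e_2<p$. The integer $e_1e_2$ thus has $p^{o(1)}$ divisors. Choose a prime $\ell\ne p$ with $5\le\ell\le p^\eta$ such that neither $\ell$ nor $\ell+1$ divides $e_1e_2$.

Since $C_\ell^2=C_{\ell^2}+\ell+1$, on each eigenform one of $C_\ell$ and $C_{\ell^2}$ has an eigenvalue of absolute value at least $1$. So $\Tr([C_n]^2[\Gamma]^2)\ge\frac12\Tr([\Gamma]^2)$ for some $n\in\{\ell,\ell^2\}$. For this $n$,
\[
(C_n\circ\Gamma)\cdot(\Gamma\circ C_n)=2\psi(n)^2e_1e_2-\Tr([C_n]^2[\Gamma]^2)<0 .
\]

Both cycles have irreducible support. Indeed, the monodromy of $X_0(pn)\to X$ is the action of $\mathrm{PSL}_2(\Z/\ell^2\Z)$ on $\PP^1(\Z/n\Z)$. After pulling back to the normalisation of $\Gamma$, it becomes a subgroup of index dividing $e_1$ or $e_2$. This subgroup contains a Sylow $\ell$-subgroup, and modulo $\ell$ it does not lie in a Borel subgroup. It is therefore the whole group, and the pulled-back cover is connected. We conclude that $C_n\circ\Gamma$ and $\Gamma\circ C_n$ have the same support.

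No non-empty finite subset of $Y(\C)$ is stable under $C_n$. The set of points that $\Gamma$ relates to a cusp is finite and stable under $C_n$, so it consists of cusps. The same holds for the transpose of $\Gamma$. Let $\mathcal C\subset\HH\times\HH$ be the preimage of $\Gamma$. It follows that the normalisation of $\mathcal C$ is a branched covering of $\HH$ under either projection.

Let $\mathcal B\subset\HH$ be the branch set of the first projection. It is finite modulo $\Gamma_0(p)$. Let $\alpha$ run over the matrices defining $C_n$. Then $\bigcup_\alpha(1\times\alpha)\mathcal C=\bigcup_\alpha(\alpha\times1)\mathcal C$. The branch sets of the two sides are $\mathcal B$ and $\bigcup_\alpha\alpha\mathcal B$, so $\mathcal B$ is empty. The same argument applies to the second projection. Hence each component of $\mathcal C$ is the graph of an automorphism $\alpha_0$ of $\HH$. This automorphism commensurates $\Gamma_0(p)$, so it lies in $\mathrm{PGL}_2^+(\Q)$.

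The group $\Gamma_0(p)$ fixes one edge of the Bruhat--Tits tree at $p$, and every other edge has an orbit of size at least $p$. As $e_1,e_2<p$, the element $\alpha_0$ preserves the fixed edge. After composing with $w$ if necessary, $\alpha_0$ is represented by a primitive integral matrix that is upper triangular modulo $p$ and has determinant $m$ prime to $p$. So $\Gamma$ is $C_m$ or $C_m'$, and $m\le e_1<p$.
\end{proof}

Put $\beta=1/\lfloor p^{1/5}\rfloor$.

\begin{proposition}\label{nef}
Let $\eta>0$, let $p$ be large in terms of $\eta$, and let $R\le2p^{1/2-14\eta}$. Let $Z$ be as in \eqref{Zdef} with $z_n=z_n'=1/n$ for all $n\le R$, except that one of $z_1,z_1'$ may be replaced by $\beta$. Then $\frac p{2R}\Sigma-Z$ is nef.
\end{proposition}

\begin{proof}
Put $a=p/(2R)\ge p^{1/2+14\eta}/4$. The degree of $Z$ over each factor is $O(R)$. Distinct components of $Z$ meet non-negatively. So \eqref{inter} and adjunction give
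\[
\Tr([Z]^2)\ll R^2+g\sum_{n\le R}\psi(n)/n^2\ll p\log p .
\]
Suppose that an irreducible curve $\Gamma$ satisfies $\Gamma\cdot Z>a(e_1+e_2)$. Then $|\Tr([\Gamma][Z])|\ge a(e_1+e_2)/2$ by \eqref{inter}. By the Cauchy--Schwarz inequality, Lemma \ref{rigid} applies. Thus $\Gamma$ is $C_m$ or $C_m'$ with $m<p$.

We now compute $\Gamma\cdot Z$ by counting fixed points. Let $\mathsf H$ denote the Hurwitz class number. For $r<p^2/4$ prime to $p$, the Eichler--Selberg formula (see \cite{sz} for the form with $w$) gives
\begin{align*}
C_r\cdot C_1&\ll\sum_{t^2<4r}\mathsf H(4r-t^2)+\sum_{u\mid r}u\le r\,p^{o(1)}&&(r>1),\\
C_r'\cdot C_1&\ll\sum_{t^2<4pr,\ p\mid t}\mathsf H(4pr-t^2)\le(r+\sqrt{pr})\,p^{o(1)}&&(r\ge1).
\end{align*}
Also $C_1^2=2-2g$. For $n\le R$ write $C_m\circ C_n=\sum_{r\mid mn}\mu_rC_r$. Then $\mu_1=\psi(m)$ if $m=n$, and $\mu_1=0$ otherwise. The relation $T_mT_n=\sum_{u\mid(m,n)}uT_{mn/u^2}$ shows that $0\le\mu_r\le\sqrt{mn/r}\,p^{o(1)}$. Let $z_\Gamma$ be the coefficient of $\Gamma$ in $Z$. Summing over $r$ and $n$, we find
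\[
\Gamma\cdot Z\le\big(mR+\sqrt{pmR}\big)p^{o(1)}-(2g-2)\,m\,z_\Gamma .
\]
If $m>R$, the right side is at most $mp^{1/2+o(1)}<am$. If $m\le R$ and $z_\Gamma=1/m$, it is at most $p^{1-14\eta+o(1)}-(2g-2)<0$. If $m=1$ and $z_\Gamma=\beta$, it is at most $p^{3/4+o(1)}-(2g-2)\beta<0$. Each case contradicts the choice of $\Gamma$.
\end{proof}

\subsection{Isogenous conjugates}
We use isogeny trees and their centres as Elkies does in \cite{elkies}.

\begin{lemma}\label{trees}
Let $\Omega$ be an orbit of non-CM points under $\operatorname{Gal}(\Qbar/\Q)\times\langle w\rangle$, with $\#\Omega\le p$.
\begin{itemize}
\item[(a)] For each $P\in\Omega$ we have $\sum_{Q\in\Omega}\deg(P,Q)^{-3/4}\le\exp O((\log p)^{3/4})$.
\item[(b)] For each function $\chi:\Omega\to\R$,
\[
\sum_{P,Q\in\Omega}\frac{\chi(P)\chi(Q)}{\deg(P,Q)}\ge\frac1{1+\log_2p}\sum_{P\in\Omega}\chi(P)^2 .
\]
\end{itemize}
\end{lemma}

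\begin{proof}
It suffices to treat one class $\Omega_0$ of the equivalence relation $\deg(P,Q)<\infty$. Its stabiliser acts transitively on it and preserves $\deg$. The set $\Omega_0$ embeds in the product over $\ell\ne p$ of the $(\ell+1)$-regular trees of $\ell$-isogenies, and $\deg=\prod_\ell\ell^{\dist_\ell}$.

Fix $\ell$, and let $o$ be the midpoint of a diameter of the image of $\Omega_0$ in the $\ell$-th tree. The greatest distance from a point to this image equals its distance to $o$ plus half the diameter. By transitivity the image lies on a sphere about $o$. Two facts follow. First, $\dist_\ell\le r$ is an equivalence relation on $\Omega_0$ for every $r\ge0$. Second, at most $\ell^{r/2}$ points of the image lie at distance $r$ from a given one, because the first half of the connecting path runs towards $o$.

For a set $S$ of primes, consider the relation ``$\dist_\ell=0$ for all $\ell\in S$''. Its classes all have the same size, so a proper refinement at least halves that size. Hence there is a set $S$ with $\#S\le\log_2p$ for which the relation is equality. The sum in (a) is then at most $\prod_{\ell\in S}(1-\ell^{-1/4})^{-1}$, which gives (a).

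For (b), write $\ell^{-\dist_\ell}=(1-1/\ell)\sum_{r\ge0}\ell^{-r}\,1_{\dist_\ell\le r}$, and multiply over the finitely many relevant primes. This expresses $1/\deg$ as a convex combination of indicator functions of equivalence relations. Each of these is a positive semidefinite kernel. The equality relation has weight at least $\prod_{\ell\in S}(1-1/\ell)\ge1/(1+\#S)$.
\end{proof}

\section{Results}\label{results}

\subsection{Proof of Theorem \ref{main}}
We may assume that $\eps\le1/2$. Put $\eta=\eps/20$ and
\[
B=p^\eta,\qquad U=dp^{4\eta},\qquad U'=p/U,\qquad R=\lceil dp^{6\eta}\rceil .
\]
Then $BU\log p\le R\le2p^{1/2-14\eta}$ and $p^{1/2}\le U'<p/\log p$.

Let $D$ denote both the set of conjugates of the given point and their sum. All points of $D$ have the same height $h$ and the same N\'eron--Tate height $\hat h$. Suppose that $h>dp^{1+\eps}$. By Proposition \ref{selfpair} we have $\hat h\asymp h$. Every point that occurs below has height at most $H=2h$, and so $M(P,Q)\ll h/p$ for all of them.

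\subsubsection{The winding relation}
Let $f=\sum a_nq^n$ be a newform of weight $2$ and level $p$, with $w$-eigenvalue $w_f$. Splitting the Mellin integral at $1/U$ gives
\[
L(f,1)=\sum_{n\ge1}\frac{a_n}n\big(e^{-2\pi n/U}-w_fe^{-2\pi n/U'}\big).
\]
Define
\[
c_U(n)=\sum_{k:\ k^2n\le U\log p}\frac{e^{-2\pi k^2n/U}}{k^2n},\qquad t=\sum_n\big(c_U(n)C_n-c_{U'}(n)C_n'\big).
\]
Only integers $n<p$ occur in $t$. As $|a_n|\le2n$, the eigenvalue of $t$ on $f$ is $L(f,1)+O(p^{-5})$.

By the theorem of Kolyvagin and Logachev \cite{kl}, if $L(f,1)\ne0$ then the quotient of $J$ attached to $f$ has finitely many rational points. The class of $D$ is rational, so its component at every such $f$ vanishes. Therefore
\begin{equation}\label{winding}
|\langle D,tD\rangle|\ll p^{-5}\langle D,D\rangle\ll p^{-5}d^2h .
\end{equation}

We now expand $\langle D,tD\rangle$ as a sum of terms $\langle P,Q'\rangle$. Those with $Q'=P$ equal $\hat h$. For the others we use $\langle P,Q'\rangle\ge-\delta(P,Q')$ when the coefficient is positive, and $\langle P,Q'\rangle\le M(P,Q')$ when it is negative. Note that $c_U(n)\le\zeta(2)/n$ and $\sum_nc_{U'}(n)\psi(n)\ll U'$. Writing $I_x$ for $I_{\{n\le x\}}$, we obtain
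\begin{equation}\label{expand}
\langle D,tD\rangle\ge\hat h\,\mathcal S-\zeta(2)\sum_{P,Q\in D}I_{U\log p}(P,Q)-O(d^2h/U).
\end{equation}
Here, with $c_U(\infty)=c_{U'}(\infty)=0$,
\[
\mathcal S=\sum_{P,Q\in D}\Big(c_U\big(\deg(P,Q)\big)-c_{U'}\big(\deg(P,wQ)\big)\Big).
\]

\subsubsection{The main term}
For all $n$ we have
\[
0\le\zeta(2)/n-c_U(n)\ll\min\big(1/n,(nU)^{-1/2}\big)\le n^{-3/4}U^{-1/4},
\]
and likewise for $U'$. Since our point is exceptional, $D$ and $wD$ are disjoint. We apply Lemma \ref{trees} to $\Omega=D\cup wD$, with $\chi=1$ on $D$ and $\chi=-1$ on $wD$. This gives
\begin{equation}\label{mainterm}
\mathcal S=\frac{\zeta(2)}2\sum_{P,Q\in\Omega}\frac{\chi(P)\chi(Q)}{\deg(P,Q)}+O\big(dp^{-\eta+o(1)}\big)\gg\frac d{\log p}.
\end{equation}

\subsubsection{The remaining terms}
Our choices give $Rp(\log p)^3/H\ll p^{-13\eta}$. So whenever Theorem \ref{vojtathm} applies, all the numbers $\gamma(P,Q)$ are less than $1$, and
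\begin{equation}\label{gammas}
\sum\gamma(P,Q)^2\le p^{-12\eta}.
\end{equation}
Call a pair $(P,Q)\in D\times D$ \emph{close} if $\deg(P^*,Q)\le B$ for some $P^*\in\{P,wP\}$, and \emph{distant} otherwise.

For the distant pairs we take $Z$ with $z_n=z_n'=1/n$ for all $n\le R$, and $D_1=D_2=D$. Theorem \ref{vojtathm} applies by Proposition \ref{nef}. By Lemma \ref{trees}(a), the sum of $z(P,Q)$ over the distant pairs is at most $dB^{-1/4}p^{o(1)}$. By \eqref{gammas} and the Cauchy--Schwarz inequality, $\sum\gamma(P,Q)\le dp^{-6\eta}$. Hence
\begin{equation}\label{distant}
\sum_{\rm distant}I_R(P,Q)\ll h\Big(\frac{d^2}R+dB^{-1/4}p^{o(1)}+dp^{-6\eta}\Big)\ll dh\,p^{-\eta/5}.
\end{equation}

For the close pairs, fix $P\in D$. We apply Theorem \ref{vojtathm} to the single pair $(P,P)$, with $z_1$ replaced by $\beta$. This removes $n=1$ from $\mathcal N$, but the term $n=1$ of $I_R(P,P)$ is empty. We also apply it to the single pair $(P,wP)$, with $z_1'$ replaced by $\beta$. In both cases $z(P,P^*)=\beta$, so
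\[
I_R(P,P^*)\ll h\big(1/R+\beta+p^{-6\eta}\big)\ll hp^{-6\eta}.
\]
If $\deg(P^*,Q)\le B$ and $\deg(Q,Q')=n\le U\log p$, then $\deg(P^*,Q')\le Bn\le R$. As $\delta\ge0$, it follows that $I_{U\log p}(P,Q)\le B\,I_R(P,P^*)$. By Lemma \ref{trees}(a), there are at most $B$ points $Q$ for which $(P,Q)$ is close. Hence
\begin{equation}\label{close}
\sum_{\rm close}I_{U\log p}(P,Q)\ll dB^2hp^{-6\eta}=dh\,p^{-4\eta}.
\end{equation}

Inserting \eqref{mainterm}, \eqref{distant} and \eqref{close} in \eqref{expand}, we get $\langle D,tD\rangle\gg dh/\log p$. This contradicts \eqref{winding} when $p$ is large. All the estimates used are effective, and so is $p_0(\eps)$.\qed

\subsection{Proof of Theorem \ref{isog}}
Gaudron and R\'emond \cite[Th\'eor\`eme 1.4]{gr} proved the following. Two isogenous elliptic curves $E,E'$ over a field of degree $d$ are related over $\Qbar$ by an isogeny of degree at most $10^7d^2(\max(h_F(E),985)+4\log d)^2$, where $h_F$ is the stable Faltings height. Between non-CM curves a cyclic isogeny has minimal degree. So if $E$ has a $K$-rational cyclic $N$-isogeny, then
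\begin{equation}\label{GR}
N\ll d^2\big(h(j(E))+\log2d\big)^2 .
\end{equation}

Choose $\eps'>0$ with $(2+\eps)(1/2-\eps')=1$. Taking $c(\eps)$ large, we may assume that every large prime $p$ satisfies $p\ge p_0(\eps')$ and $d\le p^{1/2-\eps'}$. Suppose that $E$, or a curve $p$-isogenous to it, underlies an exceptional point of $X_0(p)(K)$. Theorem \ref{main} gives $h(j(E))\ll dp^{1+\eps'}$. By \eqref{GR}, every $K$-rational cyclic isogeny from $E$ has degree $O(d^4p^{2+2\eps'})=O(p^{4-2\eps'})$. After enlarging $c(\eps)$, we conclude that
\begin{equation}\label{four}
\text{every $K$-rational cyclic isogeny from $E$ has degree less than }p^4 .
\end{equation}

Suppose that $E$ gives exceptional points at four large primes, and let $p$ be the least of them. The sum of the four kernels is a $K$-rational cyclic group of order greater than $p^4$, contrary to \eqref{four}. This proves (ii). If a non-CM point $P$ satisfies $\sigma P=wP$ for some Galois element $\sigma$, then $\sigma$ induces an automorphism of order $2$ of $\Q(P)$. So for odd $d$ all non-CM points of $X_0(p)(K)$ are exceptional, and (i) follows as well.

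For (iii), suppose that $E=E_0\to E_1\to\dots\to E_4$ is a $K$-rational cyclic chain of $p$-isogenies. By \eqref{four}, neither $E_0\to E_1$ nor $E_1\to E_2$ is exceptional. So there are Galois elements that act on the tree of $p$-isogenies of $E$ and invert these two edges. The group they generate has finite orbits on the tree, and hence a fixed point. But an inversion fixes only the midpoint of its edge, and the two midpoints differ. This contradiction proves (iii).\qed

\begin{remark}\label{limits}
The range $d\le p^{1/2-\eps}$ comes from Proposition \ref{nef}. A nef class has non-negative square, and $\Tr([Z]^2)$ has size about $p$, so $R$ cannot be much larger than $p^{1/2}$. For a single $p$-isogeny, \eqref{GR} gives a lower bound for the height of size only $p^{1/2}/d$. This is well below $dp^{1+\eps}$, which is why Theorem \ref{main} does not exclude exceptional points outright. For a non-exceptional point we have $(1-w)D=0$, and the relation \eqref{winding} carries no information.
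\end{remark}

\begin{thebibliography}{99}

\bibitem{bd} B.~S. Banwait and M.~Derickx. Towards strong uniformity for isogenies of prime degree. arXiv:2302.08350.

\bibitem{bb} Yu.~Bilu and A.~Borichev. Remarks on Eisenstein's theorem. arXiv:1112.2290.

\bibitem{bp} Yu.~Bilu and P.~Parent. Serre's uniformity problem in the split Cartan case. \emph{Ann. of Math. (2)}, 173:569--584, 2011.

\bibitem{bost} J.-B. Bost. Algebraic leaves of algebraic foliations over number fields. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 93:161--221, 2001.

\bibitem{box} J.~Box. Quadratic points on modular curves with infinite Mordell--Weil group. \emph{Math. Comp.}, 90:321--343, 2021.

\bibitem{bn} P.~Bruin and F.~Najman. Hyperelliptic modular curves $X_0(n)$ and isogenies of elliptic curves over quadratic fields. \emph{LMS J. Comput. Math.}, 18:578--602, 2015.

\bibitem{cu} L.~Clozel and E.~Ullmo. Correspondances modulaires et mesures invariantes. \emph{J. Reine Angew. Math.}, 558:47--83, 2003.

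\bibitem{dr} B.~Dwork and P.~Robba. On natural radii of $p$-adic convergence. \emph{Trans. Amer. Math. Soc.}, 256:199--213, 1979.

\bibitem{edixhoven} B.~Edixhoven. Special points on the product of two modular curves. \emph{Compositio Math.}, 114:315--328, 1998.

\bibitem{elkies} N.~D. Elkies. On elliptic $K$-curves. In \emph{Modular curves and abelian varieties}, Progr. Math. 224, pages 81--91. Birkh\"auser, 2004.

\bibitem{frey} G.~Frey. Curves with infinitely many points of fixed degree. \emph{Israel J. Math.}, 85:79--83, 1994.

\bibitem{gr} \'E.~Gaudron and G.~R\'emond. Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies. \emph{Comment. Math. Helv.}, 89:343--403, 2014.

\bibitem{gross} B.~H. Gross. Local heights on curves. In \emph{Arithmetic geometry}, pages 327--339. Springer, 1986.

\bibitem{kl} V.~A. Kolyvagin and D.~Yu. Logach\"ev. Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties. \emph{Algebra i Analiz}, 1(5):171--196, 1989.

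\bibitem{lv} E.~Larson and D.~Vaintrob. Determinants of subquotients of Galois representations associated with abelian varieties. \emph{J. Inst. Math. Jussieu}, 13:517--559, 2014.

\bibitem{manin} Yu.~I. Manin. The $p$-torsion of elliptic curves is uniformly bounded. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 33:459--465, 1969.

\bibitem{mazur77} B.~Mazur. Modular curves and the Eisenstein ideal. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 47:33--186, 1977.

\bibitem{mazur78} B.~Mazur. Rational isogenies of prime degree. \emph{Invent. Math.}, 44:129--162, 1978.

\bibitem{merel} L.~Merel. Bornes pour la torsion des courbes elliptiques sur les corps de nombres. \emph{Invent. Math.}, 124:437--449, 1996.

\bibitem{momose} F.~Momose. Isogenies of prime degree over number fields. \emph{Compositio Math.}, 97:329--348, 1995.

\bibitem{mumford} D.~Mumford. A remark on Mordell's conjecture. \emph{Amer. J. Math.}, 87:1007--1016, 1965.

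\bibitem{openai} OpenAI. Vojta's conjecture and strong Bombieri--Lang. Preprint, 11 December 2026.

\bibitem{os} E.~Ozman and S.~Siksek. Quadratic points on modular curves. \emph{Math. Comp.}, 88:2461--2484, 2019.

\bibitem{parent} P.~Parent. Heights on squares of modular curves. With an appendix by P.~Autissier. \emph{Algebra Number Theory}, 12:2065--2122, 2018.

\bibitem{pazuki} F.~Pazuki. Modular invariants and isogenies. \emph{Int. J. Number Theory}, 15:569--584, 2019.

\bibitem{ribet} K.~A. Ribet. Endomorphisms of semi-stable abelian varieties over number fields. \emph{Ann. of Math. (2)}, 101:555--562, 1975.

\bibitem{selberg} A.~Selberg. On the estimation of Fourier coefficients of modular forms. In \emph{Proc. Sympos. Pure Math.} VIII, pages 1--15. Amer. Math. Soc., 1965.

\bibitem{sz} N.-P. Skoruppa and D.~Zagier. Jacobi forms and a certain space of modular forms. \emph{Invent. Math.}, 94:113--146, 1988.

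\bibitem{turcas} G.~C. Turcas. On Serre's uniformity question and the Bombieri--Lang conjecture. arXiv:2612.13015.

\bibitem{vojta} P.~Vojta. Siegel's theorem in the compact case. \emph{Ann. of Math. (2)}, 133:509--548, 1991.

\end{thebibliography}
\end{document}
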